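# The unique ergodicity problem: a Euclidean counterexample and a positive solution for dissociated groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angel, Kechris and Lyons asked whether every amenable Polish group with metrizable universal minimal flow is uniquely ergodic. We show that the answer is no: the invariant measures on such a flow can form the Poulsen simplex. The main step is a proof that finite ordered Euclidean simplices form a Ramsey class, which answers questions of Kechris–Pestov–Todorčević and Nguyen Van Thé. We then show that the answer is yes for every permutation group that is dissociated in the sense of Barritault, Jahel and Joseph.

## 1. Introduction

A *flow* of a topological group $G$ is a continuous action on a nonempty compact Hausdorff space, and $M(G)$ denotes the universal minimal flow. The group is *extremely amenable* if $M(G)$ is a point, and *amenable* if $M(G)$ has an invariant probability measure. It is *uniquely ergodic* if there is exactly one such measure, or equivalently if every minimal flow has exactly one [AKL].

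**Unique ergodicity problem** [AKL, §15]. *Is every amenable Polish group with metrizable universal minimal flow uniquely ergodic?*

Let $\Omega$ be countable and $G\le \mathrm{Sym}(\Omega)$ closed. For finite $B\subseteq\Omega$, let $G_B$ be the pointwise stabilizer. In a unitary representation, let $p_B$ be the projection onto the $G_B$-fixed vectors. Following [BJJ], $G$ is *dissociated* if $p_Bp_{B'}=p_{B\cap B'}$ in every continuous unitary representation. Examples include all oligomorphic groups with no algebraicity and weak elimination of imaginaries [JT], and many non-oligomorphic groups [BJJ].

### Previous results

Unique ergodicity has been proved for particular families: generic graphs, hypergraphs, metric spaces and vector spaces [AKL], and homogeneous digraphs with amenable group [PS, Ja]. See [BJM] for further particular flows. The strongest general result I know is due to Jahel and Tsankov [JT]. If $G$ is transitive and oligomorphic, with no algebraicity and weak elimination of imaginaries, then the flow $\mathrm{LO}(\Omega)$ of linear orders has a fixed point or a unique invariant measure. This decides the problem for such a group only when $M(G)$ is a flow of orders.

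Euclidean metric spaces have non-uniform consistent random orderings, by a random projection argument suggested by Schulman [AKL]; see also [JP]. This did not give a counterexample, because the universal minimal flow was not known to be metrizable. The missing Ramsey statement was raised in [KPT, p. 150], posed as Questions 1 and 2 in Nguyen Van Thé's discussion of Euclidean spaces [NVT], and listed as open in [HK, Question 8.4]. It was known for colourings of points of unordered simplices, by Frankl–Rödl [FR] and Matoušek–Rödl [MR]. The extension property for partial automorphisms (EPPA) for this class is listed as open in [Hu].

### New results

For $\Delta\subseteq(0,\infty)$, let $\mathsf E_\Delta$ be the class of finite affinely independent Euclidean metric spaces with nonzero distances in $\Delta$. Let $\mathsf S_\Delta$ be the subclass of those isometric to a linearly independent set of unit vectors.

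**Theorem A.** *Let $\Delta$ be dense in $(0,\infty)$. Each of $\mathsf E_\Delta$ and $\mathsf S_\Delta$ has strong amalgamation and EPPA. The class of all linear orderings of its members has the Ramsey property and the ordering property.*

**Theorem B.** *Let $\Delta$ be countable and dense. Let $\mathbf H$ be the Fraïssé limit of $\mathsf E_\Delta$, and let $G=\mathrm{Aut}(\mathbf H)\le\mathrm{Sym}(\mathbf H)$. Then $G$ is amenable, $M(G)=\mathrm{LO}(\mathbf H)$ is metrizable, and $G$ is not uniquely ergodic. The invariant probability measures on $M(G)$ form the Poulsen simplex.*

**Theorem C.** *Every amenable dissociated permutation group with metrizable universal minimal flow is uniquely ergodic.*

Theorem C needs neither transitivity nor oligomorphicity, and it makes no assumption on the form of $M(G)$. The measure is given explicitly by (4.2). The group in Theorem B has no algebraicity, and it weakly eliminates imaginaries by Theorem A and [BJJ, §5.1]. So these two properties cannot replace dissociation in Theorem C. The problem for oligomorphic groups with algebraicity or nontrivial imaginaries is not settled here.

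### Conventions and cited theorems

Write $[n]=\{1,\dots,n\}$. We use the following properties of a class of finite structures.

- *Ramsey:* for all $A,B$ in the class and all $r$, there is $C$ in the class such that every $r$-colouring of $\mathrm{Emb}(A,C)$ is constant on $f\circ\mathrm{Emb}(A,B)$ for some $f\in \mathrm{Emb}(B,C)$.
- *Ordering property:* for every $A$ there is $C$ such that every ordering of $A$ embeds in every ordering of $C$.
- *EPPA:* every $B$ lies in some $C$ such that every partial automorphism of $B$ extends to an automorphism of $C$.

Besides textbook facts, the proofs use three results.

- **(K1)** [KPT] A countable homogeneous ordered relational structure has extremely amenable automorphism group if and only if its age is Ramsey.
- **(K2)** [KPT, 7.5] Let $M$ be the limit of a relational Fraïssé class with strong amalgamation. If the class of all orderings of its members has the Ramsey and ordering properties, then $M(\mathrm{Aut}(M))=\mathrm{LO}(M)$.
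- **(Z)** [Zu] Let $M$ be countable, homogeneous and relational, and suppose $G=\mathrm{Aut}(M)$ has metrizable $M(G)$. Then $M(G)$ is the orbit closure of a homogeneous relational expansion $M^*$ of $M$ with $\mathrm{Aut}(M^*)$ extremely amenable. The points of this orbit closure have only finitely many restrictions to each finite set.

## 2. The Ramsey theorem for simplices

A *frame* is a finite set $B$ with a real positive definite matrix $\Gamma_B$ having unit diagonal. Equivalently, it is a linearly independent set of unit vectors up to isometry. Embeddings preserve matrix entries. We use two constructions.

*Amalgamation.* Suppose the frames $B_1,\dots,B_n$ contain a common subframe $A$. Write $\operatorname{span}B_i=\operatorname{span}A\oplus W_i$ orthogonally, and place all the $B_i$ in $\operatorname{span}A\oplus W_1\oplus\dots\oplus W_n$. Their union is a frame and a strong amalgam. For $A=\emptyset$ we call it the *orthogonal union*.

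*Noise.* Let $0<\varepsilon<1$. If $(v_s)_{s\in I}$ is any finite family of unit vectors, with repetitions allowed, then
$$(1-\varepsilon)\langle v_s,v_t\rangle+\varepsilon 1_{s=t}\tag{2.1}$$
makes $I$ a frame. Conversely, if $\varepsilon$ is less than the least eigenvalue of $\Gamma_B$, then $(\Gamma_B-\varepsilon I)/(1-\varepsilon)$ defines a frame $B^-$. Applying (2.1) to $B^-$ recovers $B$.

### 2.1. Extending partial isometries

**Lemma 2.1.** *Frames have EPPA.*

*Proof.* Given $B$, fix $\varepsilon$ such that $B^-$ is defined. Let $Z$ be a standard Gaussian variable. For small $\eta>0$, choose an odd Borel function $\psi$ with finite range $\Sigma$ such that $\|\psi(Z)\|_2=1$ and $\|\psi(Z)-Z\|_2<\eta$.

For jointly Gaussian standard variables $Z,Z'$ with correlation $t$, put $h(t)=\mathbb E\,\psi(Z)\psi(Z')$. The function $h$ is continuous on $[-1,1]$, by the Hermite expansion of $\psi$. Also $h(\pm1)=\pm1$ and $|h(t)-t|\le2\eta$. Choose a right inverse $\tilde h$ of $h$ with $\tilde h(1)=1$. Then $|\tilde h(s)-s|\le 2\eta$. So for small $\eta$, applying $\tilde h$ entrywise to $\Gamma_{B^-}$ gives a positive definite matrix.

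Let $(Z_b)_{b\in B}$ be centred Gaussian with this covariance, and let $\nu$ be the law of $(\psi(Z_b))_b$ on $\Sigma^B$. Its matrix of second moments is $\Gamma_{B^-}$. Moreover, for every partial automorphism $p$ of $B$, the tuples $(x_a)_{a\in\operatorname{dom}p}$ and $(x_{p(a)})_{a\in \operatorname{dom}p}$ have the same law under $\nu$.

The probability measures on $\Sigma^B$ with this last property form a rational polytope. Hence $\nu=\sum_j\lambda_j\nu_j$, a finite convex combination of rational measures with the same property, with all $\lambda_j>0$.

Represent $\nu_j$ as the image of the uniform measure under a map $T_j\to\Sigma^B$, with $T_j$ finite. Give $T=\bigsqcup_j T_j$ the measure that spreads mass $\lambda_j$ uniformly over $T_j$. The coordinate functions $f_b\in L^2(T)$ have Gram matrix $\Gamma_{B^-}$. For each partial automorphism $p$, equality of the marginals gives $s\in\prod_j\mathrm{Sym}(T_j)$ with $f_{p(a)}=f_a\circ s$ for all $a\in\operatorname{dom}p$.

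Let $C$ be the union of the orbits of the $f_b$ under this finite group of isometries, made into a frame by (2.1). It contains $B$, and $f\mapsto f\circ s$ is an automorphism of $C$ extending $p$. ∎

### 2.2. Partite families

Call $\mathcal E\subseteq \mathrm{Emb}(A,Q)$ *partite* if $e(a)=e'(a')$ implies $a=a'$, for all $e,e'\in\mathcal E$.

**Proposition 2.2.** *Let $A,Q$ be frames, $\mathcal E\subseteq\mathrm{Emb}(A,Q)$ partite, and $r\ge1$. There is a frame $C$ such that every $r$-colouring of $\mathrm{Emb}(A,C)$ is constant on $f\circ\mathcal E$ for some $f\in\mathrm{Emb}(Q,C)$.*

*Proof.* Call a colouring *bad* if no such $f$ exists. Suppose that every frame has a bad colouring. The pullback of a bad colouring along an embedding is bad.

**Step 1: a consistent random bad colouring.** We claim there are probability measures $\mu_C$ on the bad colourings of $\mathrm{Emb}(A,C)$, one for each frame $C$, such that every embedding $C\to C'$ pulls $\mu_{C'}$ back to $\mu_C$.

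By compactness, it suffices to treat finitely many frames $C_1,\dots,C_n$. Let $B$ be their orthogonal union, and take $C\supseteq B$ from Lemma 2.1. Fix a bad colouring $\chi$ for $C$, and let $g$ be uniform in $\mathrm{Aut}(C)$. Define $\mu_{C_i}$ as the law of the colouring $e\mapsto\chi(g\circ e)$ of $\mathrm{Emb}(A,C_i)$. An embedding $C_i\to C_j$ extends to an automorphism $\hat f$ of $C$, and $g\hat f$ is again uniform. This proves the claim.

Some colour, say red, has positive probability under $\mu_A$. For $\mathcal D\subseteq\mathrm{Emb}(A,C)$, call $(C,\mathcal D)$ *positive* if all of $\mathcal D$ is red with positive $\mu_C$-probability. We will show that $(Q,\mathcal E)$ is positive, contradicting the fact that $\mu_Q$ lives on bad colourings.

Among more than $1/t$ events of probability $t$, two intersect with positive probability. Consistency therefore gives:

> **(∗)** If $(C,\mathcal D)$ is positive, there is $n$ such that, for any embeddings $f_1,\dots,f_n:C\to C'$, the pair $(C',f_i\mathcal D\cup f_j\mathcal D)$ is positive for some $i\ne j$.

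Call a pair of distinct points of $Q$ *uncovered* if it lies in the image of no member of $\mathcal E$. Let $\mathcal U$ be the set of frame matrices on the set $Q$ that agree with $\Gamma_Q$ except on uncovered pairs. It is open and convex in the coordinates given by the uncovered pairs. For each $\Gamma\in\mathcal U$, the family $\mathcal E$ consists of embeddings into $(Q,\Gamma)$. Call $\Gamma$ positive if $((Q,\Gamma),\mathcal E)$ is positive.

**Step 2: some $\Gamma\in\mathcal U$ is positive.** Consider positive pairs $(C,\mathcal D)$ where $C=\bigsqcup_{a\in A}V_a$ and $\mathcal D$ consists of all maps $e$ with $e(a)\in V_a$ for every $a$. One example is $(A,\{\mathrm{id}\})$.

Amalgamate many copies of $C$ over $C\setminus V_a$ and apply (∗). The union of the two copies selected is a pair of the same kind, with $V_a$ doubled. So there are such pairs with all parts arbitrarily large.

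As $\mathcal E$ is partite, we can then choose an injection $\iota:Q\to C$ with $\iota(e(a))\in V_a$ for all $e\in\mathcal E$ and $a\in A$. The pullback of $\Gamma_C$ along $\iota$ lies in $\mathcal U$ and is positive.

**Step 3: changing one entry preserves positivity.** Let $\Gamma\in\mathcal U$ be positive, let $\{v,w\}$ be uncovered, and put $Q_0=Q\setminus\{v,w\}$. Realize $\Gamma$ by vectors and write
$$v=v_0+\alpha x,\qquad w=w_0+\beta y,$$
where $v_0,w_0\in\operatorname{span}Q_0$, the numbers $\alpha,\beta$ are positive, and $x,y$ are unit vectors orthogonal to $Q_0$. Varying the $(v,w)$ entry inside $\mathcal U$ amounts to varying $\rho=\langle x,y\rangle$ over $(-1,1)$.

Suppose $|\rho-\rho'|<1-|\rho'|$, and put
$$K=\begin{pmatrix}|\rho'|&\rho'\\ \rho'&|\rho'|\end{pmatrix},\qquad K'=\begin{pmatrix}1-|\rho'|&\rho-\rho'\\ \rho-\rho'&1-|\rho'|\end{pmatrix}.$$
Then $K$ is positive semidefinite and $K'$ is positive definite. So $J_n\otimes K+I_n\otimes K'$ is positive definite for every $n$, where $J_n$ is the all-ones matrix. It is the Gram matrix of linearly independent unit vectors $x_1,y_1,\dots,x_n,y_n$, which we take orthogonal to $Q_0$. They satisfy
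$$\langle x_i,y_i\rangle=\rho,\qquad \langle x_i,y_j\rangle=\rho'\quad(i\neq j).$$

Put $v_i=v_0+\alpha x_i$ and $w_i=w_0+\beta y_i$. These vectors and $Q_0$ form a frame, in which each $Q_0\cup\{v_i,w_i\}$ is a copy of $(Q,\Gamma)$. By (∗), for large $n$ there are $i\ne j$ such that, with positive probability, $\mathcal E$ is red in both the $i$th and $j$th copies.

No member of $\mathcal E$ uses both $v$ and $w$. So on this event $\mathcal E$ is also red in $Q_0\cup\{v_i,w_j\}$, whose parameter is $\rho'$.

Finitely many such moves join any two points of $(-1,1)$. Any two points of the open convex set $\mathcal U$ are joined by a finite path of coordinate-parallel segments inside $\mathcal U$. Hence every matrix in $\mathcal U$ is positive, including $\Gamma_Q$. ∎

### 2.3. Proof of Theorem A

We finish with the partite construction of Nešetřil and Rödl [NR]. An *$m$-labelled frame* is a frame $P$ with a map $\ell:P\to[m]$. For an injection $\sigma:A\to[m]$, put $\mathrm{Emb}_\sigma(A,P)=\{e\in\mathrm{Emb}(A,P):\ell e=\sigma\}$.

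**Lemma 2.3.** *Given $(P,\ell)$, $\sigma$ and $r$, there is an $m$-labelled frame $P'$ such that every $r$-colouring of $\mathrm{Emb}_\sigma(A,P')$ is constant on $f\circ\mathrm{Emb}_\sigma(A,P)$ for some label-preserving embedding $f:P\to P'$.*

*Proof.* Form $A^-$ and $P^-$ with the same $\varepsilon$. The family $\mathrm{Emb}_\sigma(A,P)\subseteq\mathrm{Emb}(A^-,P^-)$ is partite. Let $C$ be the frame given for it by Proposition 2.2.

Make $P'=C\times[m]$ a frame by (2.1), with $v_{(x,i)}=x$, and label it by the second coordinate. Each $e\in\mathrm{Emb}(A^-,C)$ gives $(e,\sigma)\in\mathrm{Emb}_\sigma(A,P')$. Each $f\in \mathrm{Emb}(P^-,C)$ gives a label-preserving embedding $(f,\ell):P\to P'$. Finally, $(f,\ell)\circ e=(fe,\sigma)$ for $e\in\mathrm{Emb}_\sigma(A,P)$. So the property of $C$ gives the required property of $P'$. ∎

*Ramsey property for ordered frames.* Let $A,B$ be ordered frames. Choose $m$ such that every $r$-colouring of the $|A|$-subsets of $[m]$ has a homogeneous set of size $|B|$. Let $P_0$ be the orthogonal union of copies $B_I$ of $B$, one for each $|B|$-subset $I\subseteq[m]$, with $B_I$ labelled increasingly by $I$.

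List the increasing maps $A\to[m]$ as $\sigma_1,\dots,\sigma_s$. Obtain $P_j$ from $P_{j-1}$ and $\sigma_j$ by Lemma 2.3. Order $P_s$ so that its labelling is nondecreasing. Every member of $\mathrm{Emb}_{\sigma_j}(A,P_s)$ is then order-preserving.

Given a colouring, apply the lemma for $j=s,\dots,1$. This gives a labelled copy of $P_0$ in which each $\mathrm{Emb}_{\sigma_j}(A,P_0)$ is monochromatic. By the choice of $m$, some $B_I$ in it is a monochromatic ordered copy of $B$.

*Ordering property.* Take an ordered frame containing every ordering of $A$. Between each two consecutive points, insert a new vector orthogonal to all the others. Call the result $B$. Let $C$ be an ordered Ramsey witness for $B$ and $2$-colourings of orthogonal pairs.

Given a second order on $C$, colour each orthogonal pair according to whether the two orders agree on it. Consecutive points of $B$ are orthogonal. So on a monochromatic copy of $B$, the two orders are equal or opposite. In either case the second order contains every ordering of $A$.

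*Passing to $\mathsf E_\Delta$ and $\mathsf S_\Delta$.* If $R$ exceeds the circumradius of a simplex, the simplex lies on a sphere of radius $R$ whose centre is outside its affine hull. Thus $1-d(x,y)^2/(2R^2)$ is a frame matrix. Conversely, every frame defines a simplex by this formula. For $\mathsf E_\Delta$, fix $R$ large enough for the finitely many given structures. For $\mathsf S_\Delta$, take $R=1$.

We have constructed a frame $C$ witnessing the required instance of amalgamation, EPPA, the Ramsey property or the ordering property. Replace each distance of $C$ outside $\Delta$ by a nearby element of $\Delta$, replacing equal distances by equal distances. Positive definiteness is an open condition, so the result is still a frame. All automorphisms of $C$ survive, as do all embeddings into $C$ of structures with distances in $\Delta$. So it is still a witness. ∎

## 3. Proof of Theorem B

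By Theorem A and (K2), $M(G)=\mathrm{LO}(\mathbf H)$. The uniform random order is invariant, so $G$ is amenable.

For a second measure we use random projection, as in [AKL, JP]. Embed $\mathbf H$ isometrically in a Hilbert space. Let $(Z_x)$ be centred Gaussian with covariance $\langle x,y\rangle$, and order $\mathbf H$ by the values $Z_x$, which are almost surely distinct. The joint law of the increments depends only on distances, so this random order is $G$-invariant.

The point $y$ lies between $x$ and $z$ exactly when $Z_x-Z_y$ and $Z_z-Z_y$ have opposite signs. This has probability $\angle xyz/\pi$. Under the uniform order the probability is $1/3$. Since $\mathbf H$ contains non-equilateral triangles, the two measures differ.

To identify the simplex, we adapt an argument of Glasner and Weiss [GW]. Let $\Lambda\le G$ be countable and dense. The $G$-invariant measures are the $\Lambda$-invariant ones. They form a metrizable Choquet simplex whose extreme points are the $\Lambda$-ergodic measures. The Poulsen simplex is the unique nontrivial metrizable simplex with dense extreme points [LOS]. So it suffices to approximate any convex combination $\sum_{i=1}^m t_i\mu_i$ of ergodic measures by ergodic measures.

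Let $\lambda$ be an ergodic joining of $\mu_1,\dots,\mu_m$. Let $\nu_\varepsilon$ be the law of the centred Gaussian field $(\xi_x)_{x\in\mathbf H}$ with the positive definite covariance $e^{-\varepsilon d(x,y)^2}$.

Since $\mathbf H$ is homogeneous and unbounded, there are $g_n\in\Lambda$ with $d(x,g_ny)\to\infty$ for all $x,y$. Then $g_n\to0$ weakly on the mean-zero part of $L^2(\nu_\varepsilon)$. Hence $\nu_\varepsilon$ is weakly mixing and $\nu_\varepsilon\otimes\lambda$ is ergodic.

Partition $\mathbb R$ into intervals $I_1,\dots,I_m$ of standard Gaussian measures $t_1,\dots,t_m$. Sample $(\xi,<_1,\dots,<_m)$ from $\nu_\varepsilon\otimes\lambda$. Order the block $\{x:\xi_x\in I_i\}$ by $<_i$, and order the blocks by their indices. The law of the resulting order is an equivariant image of an ergodic measure, so it is ergodic.

As $\varepsilon\to0$, a given nonempty finite set lies entirely in block $i$ with probability tending to $t_i$. So these laws converge to $\sum_i t_i\mu_i$. ∎

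## 4. Proof of Theorem C

Let $G\le\mathrm{Sym}(\Omega)$ be dissociated and amenable, with $X=M(G)$ metrizable. Let $\mu$ be an extreme invariant probability measure on $X$. We show that $\mu$ is determined by $X$. The Krein–Milman theorem then gives uniqueness.

### 4.1. Setup

Write $G=\mathrm{Aut}(M)$ with $M$ homogeneous and relational, and take $M^*$ from (Z). The group $\mathrm{Aut}(M^*)$ fixes a linear order, which we add to the language. Thus each $\omega\in X$ carries an order $<_\omega$.

For finite $B\subseteq\Omega$, let $X_B$ be the finite set of restrictions $\omega|_B$. A *$G$-embedding* $e:B\to\Omega$ is a restriction of an element of $G$. We write $e^*\omega\in X_B$ for the pullback of $\omega$ along $e$.

By minimality, $\mu$ has full support. Let $\mathcal F_B$ be the $\sigma$-algebra of $G_B$-invariant events modulo null sets. By extremality, $\mathcal F_\emptyset$ is trivial. We need four consequences of dissociation.

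**(D1)** *If $F$ is bounded and $\mathcal F_B$-measurable, then $\mathbb E[F\mid\mathcal F_{B'}]=\mathbb E[F\mid\mathcal F_{B\cap B'}]$.* This is dissociation of $L^2(\mu)$. In particular, $\mathcal F_B$ and $\mathcal F_{B'}$ are independent when $B\cap B'=\emptyset$.

**(D2)** *For finite $S$, every continuous unitary or orthogonal representation of $G_S$ satisfies $p_Bp_{B'}=p_{B\cap B'}$ for $B,B'\supseteq S$.* Complexify if necessary and induce to $G$. The original representation is a $G_S$-subrepresentation of the induced one.

**(D3)** *We may assume that $G_Bb$ is infinite whenever $b\notin B$.* Delete the fixed points of $G$ from $\Omega$; if none remain, $G$ is trivial. In $\ell^2(\Omega)$ we have $p_B\delta_b=p_\emptyset\delta_b$. If $G_Bb$ were finite, this would make $Gb$ finite. The same identity for the set $Gb\setminus\{b\}$ would then make $b$ a fixed point.

**(D4)** *$G$ is primitive on each orbit.* Suppose a class of an invariant equivalence relation contains $a\ne b$. Its Dirac vector in the $\ell^2$-space of classes is fixed by $G_a$ and $G_b$, hence by $G$.

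### 4.2. The law of the order

Call a pair of distinct points *rigid* if its order is the same in every $\omega\in X$. Call a $G$-orbit in $\Omega$ *free* if it contains a non-rigid pair. The next lemma adapts the argument of [JT] to our setting.

**Lemma 4.1.** *Every pair not contained in a free orbit is rigid. For $a$ in free orbits, there is an equivariant family of independent $\mathcal F_a$-measurable variables $U_a$, uniform on $[0,1]$. For $a,b$ in the same free orbit, almost surely $a<b$ if and only if $U_a<U_b$.*

*Proof.* We use the following observation.

> **(†)** Let $E_a\in\mathcal F_a$, $a\in\Omega$, be an equivariant family of non-null events. If $V\subseteq X$ is open and $V\cap\bigcap_{a\in B}E_a$ is null for some finite $B$, then $V=\emptyset$.

Otherwise finitely many translates of $V$ cover $X$. A finite intersection of the $E_a$ is then null, contradicting their independence. When applying (†), we take $E_a=X$ on any orbit not mentioned.

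Let $\tau$ be the $G$-orbit of a non-rigid ordered pair, and let $\Omega_1$ be the orbit of its first coordinate. For $(a,c)\in\tau$, put $\eta_a=\mu(c<a\mid\mathcal F_a)$. This does not depend on $c$.

Call $a\neq b$ *adjacent* if $(a,c),(b,c)\in\tau$ for some $c$. For such $a,b,c$, (D1) gives
$$\mu(a<c<b\mid\mathcal F_{\{a,b\}})=\eta_b-\eta_a\quad\text{on }\{a<b\}.\tag{4.1}$$

Suppose the law of $\eta_a$ has an atom $t$. By (4.1) and (†) with $E_a=\{\eta_a=t\}$, all these events $\{a<c<b\}$ are empty. So the non-null event $\{a<c\}$ does not depend on the choice of $a$ with $(a,c)\in\tau$. It therefore belongs to $\mathcal F_c$. Taking it as $E_c$ in (†) shows that $\{c<a\}$ is empty, contradicting non-rigidity.

Thus $\eta_a$ is non-atomic. Let $U_a$ be its image under its distribution function. By (4.1), $U_a<U_b$ implies $a<b$ when $a,b$ are adjacent.

The adjacency graph on $\Omega_1$ has an edge by (D3), so it is connected by (D4). Join arbitrary $a\ne b$ in $\Omega_1$ by a path with distinct vertices. The intermediate $U$-values are independent and uniform given $\mathcal F_{\{a,b\}}$. So on $\{U_a<U_b\}$, the values increase along the whole path with positive conditional probability. Hence the event $\{U_a<U_b,\ b<a\}\in\mathcal F_{\{a,b\}}$ is null.

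It remains to exclude $(a,c)\in\tau$ with $c\notin\Omega_1$. Put $t_c=\mu(a<c\mid\mathcal F_c)$, and choose $b\ne a$ with $(b,c)\in\tau$. On $\{a<c\}$,
$$U_a=\mu(b<a\mid\mathcal F_{\{a,c\}})\le\mu(b<c\mid\mathcal F_{\{a,c\}})=t_c.$$
By non-rigidity, $\mu(t_c<s)>0$ for some $s<1$. Now (†) with $E_a=\{U_a>s\}$ and $E_c=\{t_c<s\}$ shows that $\{a<c\}$ is empty, a contradiction. ∎

For $\beta\in X_A$, let $d(\beta)$ be the number of elements of $X_A$ with the same order as $\beta$. We will prove
$$\mu(\omega|_A=\beta)=\frac1{d(\beta)}\prod_{\Omega'\text{ free orbit}}\frac1{|A\cap\Omega'|!}.\tag{4.2}$$

Fix a nonempty finite $A$ and an order on it that occurs in $X_A$. Use this order to identify $A$ with $[k]$. Let $D\subseteq X_A$ be the set of expansions with this order. Put $d=|D|$ and $O=\{\omega:\omega|_A\in D\}$.

By Lemma 4.1, $\mu(O)$ is the product in (4.2). So it suffices to prove
$$\mu(\omega|_A=\beta\mid O)\ge 1/d\qquad\text{for all }\beta\in D.\tag{4.3}$$

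### 4.3. An auxiliary extremely amenable group

The age of $M^*$ has strong amalgamation. To see this, let $b\notin B$, and let $V$ be the non-null event that $\omega$ agrees with $M^*$ on $B\cup\{b\}$. By (D3), choose $g_1,g_2,\ldots\in G_B$ with the points $g_ib$ distinct. For every $n$, some $\omega$ lies in $n$ of the sets $g_iV$. Finite substructures of $\omega$ embed in $M^*$, so by homogeneity the $\mathrm{Aut}(M^*)_B$-orbit of $b$ is infinite. Thus $M^*$ has no algebraicity, which is equivalent to strong amalgamation.

Let $\mathcal O_k$ be the class of finite linear orders $\prec$ with a nondecreasing labelling $\ell$ into $[k]$. It has strong amalgamation, and it is Ramsey by the product Ramsey theorem. Let $\mathcal L$ be the class of finite sets carrying both a structure from the age of $M^*$ and an unrelated structure from $\mathcal O_k$. This is a Fraïssé class, and its limit has the form $N=(M^*,\prec,\ell)$. Put $L=\mathrm{Aut}(N)\le G$.

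**Lemma 4.2.** *$\mathcal L$ is Ramsey, so $L$ is extremely amenable.*

*Proof.* This is Bodirsky's superposition argument [Bo]. Take two members of $\mathcal L$, with reducts $A_1,B_1$ in the age of $M^*$ and $A_2,B_2$ in $\mathcal O_k$. Both classes are Ramsey. The usual product argument gives $C_1,C_2$ such that every $r$-colouring of $\mathrm{Emb}(A_1,C_1)\times\mathrm{Emb}(A_2,C_2)$ is constant on some $f_1\mathrm{Emb}(A_1,B_1)\times f_2\mathrm{Emb}(A_2,B_2)$.

For $i=1,2$, duplicate the points of $C_i$ one at a time using strong amalgamation. This puts a structure of the $i$th class on $C_1\times C_2$ for which every section of the $i$th projection is an embedding. A pair of embeddings $(e_1,e_2)$ then gives an $\mathcal L$-embedding $a\mapsto(e_1a,e_2a)$, compatibly with composition. So $C_1\times C_2$ is a Ramsey witness. Now apply (K1). ∎

An *edge* is a $G$-embedding $e:A\to\Omega$ with $\ell(e(i))=i$ for all $i$ and $e^*M^*\in D$. Its *type* is $\alpha(e)=e^*M^*$. Every type in $D$ occurs. Two edges have the same type exactly when they lie in the same $L$-orbit.

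Let $\mathcal R=\bigcup_B L^\infty(\mathcal F_B)$, with real scalars. By Gelfand duality, its norm closure is $C(Y)$ for a compact space $Y$. This identification preserves products, order and minima. In particular:

- An inequality between elements of $\mathcal R$ that holds almost everywhere holds at every point of $Y$.
- A nonnegative element has positive expectation exactly when it is positive somewhere on $Y$.

Elements of $\mathcal R$ have open stabilizers, so $Y$ is a $G$-flow. The inclusion $C(X)\subseteq C(Y)$ gives a $G$-map $Y\to X$, written $y\mapsto\bar y$.

Let $Y_0$ be the closed $L$-invariant set of those $y$ for which $<_{\bar y}$ agrees with $\prec$ on each free orbit. Let $W$ be the set of $L$-fixed points in $Y_0$.

For $F\in L^\infty(\mathcal F_A)$ and $e=g|_A$, put $F_e=gF$. If $y\in W$ and $e$ is an edge, then $F_e(y)$ depends only on the type of $e$. Choose an edge $e_\alpha$ of each type, and set
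$$\langle F\rangle_y=\frac1d\sum_{\alpha\in D}F_{e_\alpha}(y).$$

**Proposition 4.3.** *For every $F\in L^\infty(\mathcal F_A)$,*
$$\sup_{y\in W}\langle F\rangle_y\ge\mathbb E[F\mid O].$$

We first deduce the theorem, and then prove the proposition.

### 4.4. Proposition 4.3 implies (4.3)

Suppose (4.3) fails for $\beta$. Apply the proposition to $F=1_{\{\omega|_A\ne\beta\}}$. We get $y\in W$ with $\langle F\rangle_y>1-1/d$. Since $F$ takes only the values $0$ and $1$, it follows that $e^*\bar y\neq\beta$ for every edge $e$.

For $\gamma\in X_B$ and a $<_\gamma$-nondecreasing map $w:B\to[k]$, choose an embedding $f$ of $(\gamma,<_\gamma,w)\in\mathcal L$ into $N$. Define
$$\theta(\gamma,w)=f^*\bar y\in X_B.$$
This does not depend on $f$, because $\bar y$ is $L$-fixed. It has three properties.

1. $\theta(\gamma,w)$ has the same order as $\gamma$. This is automatic on rigid pairs, and it holds within free orbits because $y\in Y_0$.
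2. $e^*\theta(\gamma,w)=\theta(e^*\gamma,we)$ for every $G$-embedding $e$ into $B$.
3. Write $\theta_w=\theta(\cdot,w):D\to D$ for nondecreasing $w:[k]\to[k]$. Then $\theta_{\mathrm{id}}$ omits $\beta$.

By minimality and compactness, there is a finite $B$ with the following property. For all $\gamma\in X_B$ and $\beta'\in D$, some $G$-embedding $e:A\to B$ has $e^*\gamma=\beta'$.

Take $n$ large, and list all nondecreasing maps $[n]\to[k]$ as $w_1,\dots,w_q$. For increasing $\sigma:[k]\to[n]$, put
$$\Theta_\sigma=\theta_{w_q\sigma}\circ\dots\circ\theta_{w_1\sigma}:D\to D.$$
One factor is $\theta_{\mathrm{id}}$, and $D$ is finite. So $\Theta_\sigma$ omits some $\beta_\sigma\in D$. By Ramsey's theorem, there are $J\subseteq[n]$ of size $|B|$ and $\beta'\in D$ such that $\beta_\sigma=\beta'$ whenever $\sigma$ maps into $J$.

Take any $\gamma_0\in X_B$, and let $\iota:(B,<_{\gamma_0})\to J$ be the increasing bijection. Set $\gamma_i=\theta(\gamma_{i-1},w_i\iota)$. By property 1, all the $\gamma_i$ have the same order.

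Choose $e$ with $e^*\gamma_q=\beta'$. It is increasing, because $\beta'\in D$. Property 2 now gives $\beta'=\Theta_{\iota e}(e^*\gamma_0)$, a contradiction. ∎

### 4.5. A compactness lemma

This part uses Furstenberg–Zimmer relative compactness, along a family of $\sigma$-algebras like those in Tao's infinitary proof of hypergraph removal [Ta].

Let $\mathcal B$ be the $\sigma$-algebra generated by the $U_a$. For finite $S\subseteq\Omega$, put
$$\mathcal G_S=\mathcal B\vee\bigvee_{B\not\supseteq S}\mathcal F_B,\qquad P_S=\mathbb E[\,\cdot\mid\mathcal G_S],$$
where $B$ ranges over finite sets. Thus $\mathcal G_\emptyset=\mathcal B$ and $\mathcal G_{S\cup T}=\mathcal G_S\vee\mathcal G_T$. We need two facts.

**(P1)** *$P_S$ preserves every $L^\infty(\mathcal F_B)$.* If $S\subseteq B$, then $P_S$ commutes with $G_B$. Otherwise it is the identity on this space.

**(P2)** *If $R\subseteq S$ and $j\in\Omega$, then $P_S$ preserves $L^2(\mathcal G_{R\cup\{j\}})$.* This space is the closed span of products $\psi\phi$, with $\psi\in L^\infty(\mathcal G_R)$ and $\phi\in L^\infty(\mathcal F_B)$ for some $B\not\ni j$. We have $P_S(\psi\phi)=\psi P_S\phi$, so (P1) applies.

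List the subsets of $A=[k]$ as $S_0=\emptyset,S_1,\dots,S_{2^k-1}$, in increasing order of $\sum_{i\in S}2^{i}$. For $0\le n\le2^k$, put
$$\mathcal A_n=\{F\in L^\infty(\mathcal F_A): F\text{ is }\mathcal G_{S_j}\text{-measurable for all }j\ge n\}.$$
Then $\mathcal A_{2^k}=L^\infty(\mathcal F_A)$, and the elements of $\mathcal A_0$ are $\mathcal B$-measurable.

**Lemma 4.4.** *Let $S=S_n$ and $F\in\mathcal A_{n+1}$, with $0\le F\le1$. Then $P_SF\in\mathcal A_n$. For every $\delta>0$, there is also an indicator $I\in\mathcal A_n$ with $\mathbb EI<\delta$ and the following property. For every $\eta>0$ there is $m$ such that, whenever $G$-embeddings $e_1,\dots,e_m$ of $A$ agree on $S$ and $T=e_1(S)$,*
$$\min_{i\ne j}P_T\big[(F_{e_i}-F_{e_j})^2\big]\le\eta^2+\sum_i I_{e_i}.\tag{4.4}$$

*Proof.* Disintegrate $\mu=\int\mu_z\,dz$ over $\mathcal G_S$, so that $L^2(\mu)=\int^\oplus L^2(\mu_z)\,dz$. Let $\mathcal K$ be the Hilbert space of square-integrable fields of Hilbert–Schmidt operators on the fibres. Equivalently, it is $L^2$ of the relatively independent square.

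For $\phi,\phi'\in\mathcal R$, let $\phi\otimes\phi'$ be the field $\xi\mapsto\phi\, P_S(\phi'\xi)$. These fields span a dense subspace of $\mathcal K$. Hence $G_S$ acts continuously on $\mathcal K$ by conjugation.

**Step 1: the projections $q_B$.** Call a measurable field of orthogonal projections *finite* if its rank is uniformly bounded. For finite $B\supseteq S$, the $G_B$-invariant finite fields form a directed family. Let $q_B$ be their supremum. It is $G_B$-invariant, commutes with multiplication by $L^\infty(\mathcal G_S)$, and increases with $B$.

Every $G_B$-invariant $K\in\mathcal K$ satisfies $q_BK=K$. Indeed, the fields $1_{[1/m,\infty)}(K_zK_z^*)\,1_{\{\|K_z\|_{HS}\le m\}}$ are finite and invariant, and they exhaust its range. Taking $K=\phi\otimes1$ gives $q_B\phi=\phi$ for $\phi\in L^\infty(\mathcal F_B)$.

We claim that
$$q_Bq_{B'}=q_{B\cap B'}\qquad(B,B'\supseteq S).\tag{4.5}$$
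Let $\pi,\pi'$ be finite fields invariant under $G_B,G_{B'}$ respectively, and put $u=1-q_{B\cap B'}$. The element $u\pi u\in\mathcal K$ is $G_B$-invariant. It is orthogonal to every $G_{B\cap B'}$-invariant $K$, since $uK=0$. By (D2),
$$0=\langle u\pi u,\pi'\rangle_{\mathcal K}=\|\pi u\pi'\|_{\mathcal K}^2.$$
Passing to suprema gives $q_Buq_{B'}=0$, which is (4.5).

**Step 2: $q_SF=F$.** Let $j\in A\setminus S$. The set $S\cup\{j\}$ comes after $S$, so $F$ is $\mathcal G_{S\cup\{j\}}$-measurable. Thus $F$ lies in the closed span of products $\psi\phi$ with $\psi\in L^\infty(\mathcal G_S)$, $\phi\in L^\infty(\mathcal F_B)$ and $S\subseteq B\not\ni j$.

For each such product, (4.5) gives $q_A(\psi\phi)=q_{A\cap B}(\psi\phi)$, which lies in the range of $q_{A\setminus\{j\}}$. Since $F=q_AF$, we get $q_{A\setminus\{j\}}F=F$. Multiplying these projections over $j\in A\setminus S$ and using (4.5) gives $q_SF=F$. If $S=A$, this is immediate.

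**Step 3: the indicator.** By Step 2, for $l\ge1$ we can choose finite $G_S$-invariant fields $\pi_l$ with $\|F-\pi_lF\|_2^2<\delta\,2^{-l}l^{-2}$. Put
$$b_l=P_S[(F-\pi_lF)^2]=P_S[F^2]-P_S[F\cdot\pi_lF].$$
Let $I$ be the indicator of $\bigcup_l\{b_l>l^{-2}\}$. By Markov's inequality, $\mathbb EI<\delta$.

For $g\in G_S$, on fibres where $gI=0$, the vector $gF$ is within $1/l$ of the unit ball of the range of $\pi_l$. That range has uniformly bounded dimension. So there is $m$ such that, among any $m$ such vectors, two are within $3/l$ of each other. Choose $l$ with $3/l\le\eta$. This proves (4.4) when the $e_i$ fix $S$ pointwise. Translating by an element of $G$ gives the general case.

**Step 4: measurability.** The functions $P_SF$ and $b_l$ are bounded, $G_A$-invariant and $\mathcal G_S$-measurable. It remains to show that they are $\mathcal G_{S'}$-measurable for every $S'$ after $S$.

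The largest element $j$ of $S\triangle S'$ lies in $S'$. The set $S''=(S\cap S')\cup\{j\}$ is contained in $S'$ and still comes after $S$. So $F$ is $\mathcal G_{S''}$-measurable. By (P2), so are $P_SF$ and $P_S[F^2]$.

Approximate $\pi_l$ in $\mathcal K$ by a finite sum $\sum_i\phi_i\otimes\phi_i'$, with all factors in some $L^\infty(\mathcal F_B)$. Since $\pi_l$ is $G_S$-invariant, (D3) lets us translate the approximation so that $j\notin B$. The factors are then $\mathcal G_{S''}$-measurable.

The map $K\mapsto P_S[F\cdot KF]$ is bounded from $\mathcal K$ to $L^2(\mu)$. So $P_S[F\cdot\pi_lF]$ is an $L^2$-limit of sums $\sum_iP_S[F\phi_i]\,P_S[F\phi_i']$. These are $\mathcal G_{S''}$-measurable by (P2). Hence $P_SF$, all the $b_l$, and $I$ belong to $\mathcal A_n$. ∎

### 4.6. Proof of Proposition 4.3

We prove the inequality for $F\in\mathcal A_n$, by induction on $n$.

**The case $n=0$.** By (D1), the family $(U_b)_{b\notin A}$ is independent of $\mathcal F_A$. Since $F$ is measurable for both $\mathcal B$ and $\mathcal F_A$, it is a function of the $U_i$ with $i\in A$ in a free orbit. The event $O$ is determined by the same variables.

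Put $t=\mathbb E[F\mid O]$. In these coordinates, $\{F\ge t\}\cap O$ has positive Lebesgue measure. Choose a density point $(u_i)$ in this set, with distinct coordinates in $(0,1)$. For each free orbit $\Omega'$, choose
$$0<u(\Omega',1)<\dots<u(\Omega',k)<1$$
with $u(\Omega',i)=u_i$ whenever $i\in A\cap\Omega'$.

Given a finite $B$, condition on $|U_x-u(Gx,\ell(x))|<\varepsilon$ for all $x\in B$ in free orbits. As $\varepsilon\to0$, the conditional probability that $F_e\ge t$ for every edge $e$ in $B$ tends to $1$. The conditional probability that the order on $B$ agrees with $\prec$ within each free orbit is at least $1/|B|!$ for small $\varepsilon$. So the two events occur together with positive probability.

By compactness, $\{y\in Y_0:F_e(y)\ge t\text{ for all edges }e\}$ is nonempty. It is closed and $L$-invariant, so it meets $W$ by Lemma 4.2.

**The inductive step.** Let $F\in\mathcal A_{n+1}$ and $S=S_n$. By an affine rescaling we may assume $0\le F\le1$. Fix $0<\varepsilon<1/2$, and take $I$ from Lemma 4.4 with $2d\,\mathbb E[I\mid O]<\varepsilon$.

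Since $O\in\mathcal B$, we have $\mathbb E[P_SF\mid O]=\mathbb E[F\mid O]$. The induction hypothesis gives $y\in W$ with
$$\langle P_SF-2dI\rangle_y>\mathbb E[F\mid O]-2\varepsilon>-1.$$
If $I_e(y)=1$ for some edge $e$, the left side would be at most $-1$. Hence
$$I_e(y)=0\text{ for every edge }e,\qquad \langle P_SF\rangle_y>\mathbb E[F\mid O]-2\varepsilon.\tag{4.6}$$

Call $e(S)$ the *face* of an edge $e$. Edges with the same face agree on $S$, because of the labels. For a face $T$, define a Radon probability measure $\kappa_T$ on $Y$ by
$$\int\Phi\,d\kappa_T=(P_T\Phi)(y)\qquad(\Phi\in\mathcal R).$$
This makes sense by (P1). As $y$ is $L$-fixed, $h\kappa_T=\kappa_{hT}$ for $h\in L$.

**Claim.** *If $e,e'$ have the same type and the same face $T$, then $F_e=F_{e'}$ on $\operatorname{supp}\kappa_T$.*

For edges with a common face $T$, put $\rho(e,e')=\|F_e-F_{e'}\|_{L^2(\kappa_T)}$. This is $L$-invariant. Fix $\eta>0$ and take $m$ from Lemma 4.4. Evaluate (4.4) at $y$ and use (4.6). It follows that, for each face, the edges with that face are covered by fewer than $m$ closed $\rho$-balls of radius $\eta$.

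Number these balls for each face, and colour each edge by the number of a ball containing it. If $e,e'$ have the same type and face, the Ramsey property of $\mathcal L$ gives $h\in L$ such that $he$ and $he'$ have the same colour. Thus $\rho(e,e')=\rho(he,he')\le2\eta$. Since $\eta$ is arbitrary and both functions are continuous, the claim follows.

Choose one face $T$ from each $L$-orbit of faces, and let $D_T$ be the set of types of edges with face $T$. These sets partition $D$. For $\alpha\in D_T$, choose $e_\alpha$ with face $T$. Let $z_T$ maximize $\sum_{\alpha\in D_T}F_{e_\alpha}$ on $\operatorname{supp}\kappa_T$, and put $t_\alpha=F_{e_\alpha}(z_T)$. A maximum is at least the average, so
$$\frac1d\sum_{\alpha\in D}t_\alpha\ge\langle P_SF\rangle_y.\tag{4.7}$$
By the claim and equivariance, for every face $T$ there is a point of $\operatorname{supp}\kappa_T$ at which $F_e=t_{\alpha(e)}$ for all edges $e$ with face $T$.

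We now realize these values, as lower bounds, for all faces at once. Take finitely many edges, with distinct faces $T_1,\dots,T_s$, and let $\eta>0$. Put
$$\Phi_i=\prod_{e}\big(F_e-t_{\alpha(e)}+\eta\big)_+,$$
where the product runs over the chosen edges with face $T_i$. This function is positive at a point of $\operatorname{supp}\kappa_{T_i}$, so $(P_{T_i}\Phi_i)(y)>0$.

Let $\Psi$ be the indicator that, on some given finite set, the order agrees with $\prec$ within each free orbit. It is $\mathcal B$-measurable, and $\Psi(y)=1$.

Let $B_i$ be the union of the images of the chosen edges with face $T_i$. By (P1), both $\Phi_i$ and $P_{T_i}\Phi_i$ belong to $L^\infty(\mathcal F_{B_i})$. The only points of $B_i$ with labels in $S$ are those of $T_i$. So $T_j\not\subseteq B_i$ for $j\ne i$, and both functions are $\mathcal G_{T_j}$-measurable. Conditioning one factor at a time gives
$$\mathbb E\Big[\Psi\prod_i\Phi_i\Big]=\mathbb E\Big[\Psi\prod_iP_{T_i}\Phi_i\Big]>0.$$
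The last inequality holds because the integrand is nonnegative and is positive at $y$.

Thus $\Psi\prod_i\Phi_i$ is positive somewhere on $Y$. By compactness, the set
$$\{y'\in Y_0: F_e(y')\ge t_{\alpha(e)}\text{ for every edge }e\}$$
is nonempty. It is closed and $L$-invariant, so it contains some $y'\in W$. By (4.6) and (4.7),
$$\langle F\rangle_{y'}>\mathbb E[F\mid O]-2\varepsilon.$$
This completes the induction. Proposition 4.3, formula (4.2) and Theorem C follow. ∎
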